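# Asymptotics for the low moments of character sums of almost every length

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harper proved that character sums to a prime modulus $r$ typically have better than squareroot cancellation, and later proved matching lower bounds for their low moments. We replace these order of magnitude estimates by an asymptotic formula, and determine the limiting distribution. The result holds for a set of lengths $x\in[1,r]$ of logarithmic density $1-o(1)$. It also holds for every length for which $\min(x,r/x)$ tends to infinity and is $r^{o(1)}$. The proofs are unconditional.

## 1. Introduction

Let $r$ be a large prime. Put $S(x,\chi)=\sum_{a\le x}\chi(a)$ and $L=\min(x,r/x)$.

### Previous results

Harper [H1] proved, uniformly for $1\le x\le r$ and $0\le q\le1$, that
$$
\frac1{r-1}\sum_{\chi \bmod r}|S(x,\chi)|^{2q}\ll\Big(\frac{x}{1+(1-q)\sqrt{\log\log 10L}}\Big)^q. \tag{1.1}
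$$
He proved the analogous bounds for zeta sums and for multiplicatively twisted character sums. In [H2] he proved matching lower bounds for $x\le r^{0.499}$, where any fixed exponent below $1/2$ is allowed. He also announced a companion paper extending the lower bound for $S(x,\chi)$ to $x\le0.99r$.

More is known in the random model. Let $\Omega$ be the compact group of completely multiplicative unimodular functions $f$, with Haar measure $\mathbb P$. Put $P_0=1$ and $P_j=\exp(e^j)$ for $j\ge1$, and define
$$
F_j(t)=\prod_{p\le P_j}\Big(1-\frac{f(p)}{p^{1/2+it}}\Big)^{-1},\qquad \Delta_j=\prod_{p\le P_j}\Big(1-\frac1p\Big)\asymp e^{-j},\qquad M_j=\Delta_j|F_j|^2 .
$$
Building on Saksman and Webb [SW], Gorodetsky and Wong proved the following (see also [HKK]).

**Theorem GW** ([GW, §1.2]). *There is a non-atomic random Radon measure $m=m_f$ on $\mathbb R$, the critical chaos, such that*
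$$\sqrt j\int g(t)M_j(t)\,dt\to\int g\,dm$$
*in probability, for every continuous $g$ with $g(t)\ll(1+|t|)^{-2}$. The variable*
$$V=\frac1{2\pi}\int\frac{m(dt)}{1/4+t^2}$$
*is almost surely positive, and $\mathbb EV^q<\infty$ for $0<q<1$.*

They deduced that $(\log\log x)^{1/4}x^{-1/2}\sum_{a\le x}f(a)$ converges in law to $\sqrt V Z$. Here and below $Z$ is an independent complex Gaussian with $\mathbb E|Z|^2=1$.

By equidistribution, this limit law passes to characters when $x$ grows sufficiently slowly with $r$. Beyond that, I know of no previous limit law or asymptotic formula for the moments (1.1) with $0<q<1$ and $L\to\infty$.

### New results

Fix $0<q<1$ and put
$$
N(x,\chi)=\frac{(\log\log L)^{1/4}}{\sqrt x}|S(x,\chi)|,\qquad \mathcal M(r,x)=\frac1{r-1}\sum_\chi N(x,\chi)^{2q},
$$
$$
\mathcal E(r,x)=\big|\mathcal M(r,x)-\Gamma(1+q)\mathbb EV^q\big|+\sup_{\lambda\ge0}\Big|\frac{\#\{\chi:N(x,\chi)>\lambda\}}{r-1}-\mathbb Ee^{-\lambda^2/V}\Big| .
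$$
Thus $\mathcal E\to0$ means that $N(x,\chi)$ converges in law to $\sqrt V|Z|$, and that
$$
\frac1{r-1}\sum_{\chi\bmod r}\Big|\sum_{a\le x}\chi(a)\Big|^{2q}\sim\Gamma(1+q)\,\mathbb EV^q\,\Big(\frac x{\sqrt{\log\log L}}\Big)^q. \tag{1.2}
$$

**Theorem 1.**

(a) *If $L\to\infty$ and $L=r^{o(1)}$, then $\mathcal E(r,x)\to0$.*

(b) *For all $\delta,\varepsilon>0$ there are $H_0,L_0$ with the following property. If $H\ge H_0$ and each of the lengths $2x,4x,\dots,2^Hx$ satisfies $L_0\le L\le r^{1/2-\delta}$, then $\mathcal E\le\varepsilon$ for all but at most $\varepsilon H$ of these lengths.*

*Consequently there are sets $\mathcal X_r\subset[1,r]$ with $\int_{\mathcal X_r}dx/x\sim\log r$ such that $\mathcal E(r,x)\to0$ uniformly for $x\in\mathcal X_r$.*

(c) *Whenever $L\to\infty$, we have $\mathcal M(r,x)\le\mathbb EV^q+o(1)$. If also $L\le r^{1/2-\delta}$ with $\delta>0$ fixed, then $\mathcal M(r,x)\ge2^{q-1}\mathbb EV^q-o(1)$.*

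Since $\Gamma(1+q)>0.885$, part (c) gives an upper bound for every length that is asymptotically within a factor $1.13$ of (1.2). We do not prove (1.2) at a prescribed length such as $r^{1/3}$ or $r^{1/2}$. Our results give no rate of convergence and no uniformity as $q\to1$.

**Theorem 2.** *Parts (a) and (b), with $L$ replaced by $x$, also hold for:*

* *the sums $\sum_{a\le x}g(a)\chi(a)$, uniformly in $g\in\Omega$ (for example, the Liouville function);*
* *the sums $\sum_{a\le x}a^{it}$, with $t$ uniform on $[0,T]$ and $r$ replaced by $T$.*

Both theorems follow from a statement that uses only orthogonality. Call a probability measure $\mathbb P^*$ on $\Omega$ *$R$-orthogonal* if $\mathbb E^*f(a)\overline{f(b)}=1_{a=b}$ for all $a,b\le R$.

Write $\hat w(t)=\int w(v)e^{-itv}dv$. Let $\mathcal W$ be the space of functions $w:\mathbb R\to\mathbb C$ that are $C^1$ off a finite set and satisfy
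$$w(v)\ll e^{-|v|/2},\qquad w'(v)\ll e^{|v|},\qquad \hat w(t)\ll(1+|t|)^{-1}.$$
This space is translation invariant. For $w\in\mathcal W$ put
$$
X(x;w)=(\log\log x)^{1/4}\sum_{a\le R}\frac{f(a)}{\sqrt a}\,w\Big(\log\frac xa\Big),\qquad V_w=\frac1{2\pi}\int|\hat w|^2dm .
$$

**Theorem 3.** *Fix $w\in\mathcal W$ and $\delta>0$. Let $f$ have an $R$-orthogonal law $\mathbb P^*$.*

(a) *If $x\to\infty$ and $x=R^{o(1)}$, then $X(x;w)\to\sqrt{V_w}Z$ in law.*

(b) *Let $\Phi:\mathbb C\to\mathbb R$ be bounded and Lipschitz, and let $\varepsilon>0$. There are $H_0,x_0$, independent of $R$ and $\mathbb P^*$, such that*
$$\frac1H\sum_{u=1}^H\big|\mathbb E^*\Phi(X(2^ux;w))-\mathbb E\Phi(\sqrt{V_w}Z)\big|\le\varepsilon$$
*whenever $H\ge H_0$, $x\ge x_0$ and $R\ge(2^Hx)^{2+\delta}$.*

(c) *If $x\to\infty$ and $R\ge x^{1+\delta}$, then $X(x;w)$ is tight, and every subsequential limit $X$ satisfies $\mathbb E|X|^{2q}\le\mathbb EV_w^q$. If $R\ge x^{2+\delta}$, then also $\mathbb E|X|^{2q}\ge2^{q-1}\mathbb EV_w^q$.*

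### Method

In §3 we show that if $R\ge x^{k+\delta}$, then any limit of $X(x;w)$ has Gaussian conditional moments up to an order depending on $k$. Conditioning on small primes and discarding high points of the Euler product are ideas of Harper [H1, H2], and a global damping factor appears in [GW]. We turn the damped sum into a short polynomial using the analyticity of the heat semigroup, in the spirit of [MN, EI].

When $x$ is a power of $r$, only finitely many moments are available. To get past this, we prove in §4 that the critical chaos concentrates near points that satisfy no short additive relation. In §5 we show that, for a process with such a spectral measure, the second and fourth moments already force Gaussian behaviour at almost all times. This step is inspired by the Foiaş–Strătilă theorem in ergodic theory [FS].

## 2. Random Euler products

We repeatedly use a standard subgaussian estimate. If $\xi_p$ are independent and centred, and $\|\xi_p\|_k\le c_p\sqrt k$ for all $k\ge2$, then $\|\sum\xi_p\|_k\ll(k\sum c_p^2)^{1/2}$, and the corresponding Gaussian tail bound holds.

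Let $\mathcal F_j=\sigma(f(p):p\le P_j)$, and put
$$G_j(t)=\log(\Delta_jM_j(t))=2\sum_{p\le P_j}\log\frac{1-1/p}{|1-f(p)p^{-1/2-it}|}.$$
Let $\mathbb Q_t$ be the product measure that has density $M_j(t)$ with respect to $\mathbb P$ on each $\mathcal F_j$. Under $\mathbb Q_t$, the density of $f(p)p^{-it}$ is the Poisson kernel at the point $p^{-1/2}$.

By the Poisson formula, the summands of $G_j(t)$ are centred under $\mathbb Q_t$. They are $O(p^{-1/2})$ and have variance $\asymp1/p$. So under $\mathbb Q_t$, the sequence $(G_j(t))_j$ is a random walk with independent, centred, uniformly subgaussian steps of variance $\asymp1$. Its law does not depend on $t$.

**Lemma 2.1.** *For any walk $S_j=\xi_1+\dots+\xi_j$ with such steps, and any $y\ge1$, the probability that $S_j\le y+j^{1/4}$ for all $j\le k$ is $O(y/\sqrt k)$.*

*Proof* (cf. [DSW]). Let $\tau$ be the first time the inequality fails, and let $\pi_k$ be the probability that $\tau>k$. The second and fourth moments give $\mathbb ES_k^-\gg\sqrt k$. Both $S_k^-$ and $1_{\tau>k}$ decrease in each step. So Harris's correlation inequality and optional stopping give
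$$\sqrt k\,\pi_k\ll\mathbb E[S_k^-;\tau>k]\le\mathbb ES_{\tau\wedge k}^-=\mathbb ES_{\tau\wedge k}^+\ll y+\mathbb E(\tau\wedge k)^{1/4}.$$
The last step uses $S_{\tau\wedge k}^+\le y+2(\tau\wedge k)^{1/4}+\sum_j(\xi_j-j^{1/4})^+$.

Put $C=1+\max_{j\le k}\sqrt j\,\pi_j$. Then
$$\mathbb E(\tau\wedge k)^{1/4}\ll1+\sum_j j^{-3/4}\min(1,C/\sqrt j)\ll\sqrt C.$$
Hence $C\ll y+\sqrt C$, and so $C\ll y$. ∎

**Lemma 2.2.** *Let $g$ be a random $C^1$ function on an interval $I$ with $1\le|I|\le e^j$. Suppose $\|g(t)\|_k\le\sigma\sqrt k$ and $\|g'(t)\|_k\le\sigma e^j\sqrt k$ for all $t\in I$ and $k\ge2$. Then $\|\sup_I|g|\|_k\ll\sigma\sqrt{k+j}$.*

*Proof.* We may assume $k\ge j$. We have $\sup|g|^k\le\int_I|g|^k+k\int_I|g|^{k-1}|g'|$. By Hölder's inequality, the expectation is at most $2ke^{2j}(\sigma\sqrt k)^k$. ∎

**Lemma 2.3.** *Fix $T\ge1$. Almost surely under $\mathbb P$, there is $K$ such that, for all $j\ge1$ and $|t|\le T$,*
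$$G_j(t)\le K+j^{1/4},\qquad|G_j'(t)|\le Kje^j. \tag{2.1}$$

*Proof.* The summands of $G_j'(t)$ are $O(p^{-1/2}\log p)$, and by symmetry they are centred under $\mathbb Q_t$. Hence $\mathbb E|M_j'(t)|=\mathbb E_{\mathbb Q_t}|G_j'(t)|\ll e^j$. It follows that $\mathbb E\sup_{|t|\le T}e^{G_j(t)}\ll_T1$.

For large $j$, Lemma 2.2 applies to $G_j'$ under $\mathbb P$ with $\sigma\asymp e^j$. It gives $\|\sup|G_j'|\|_j\ll\sqrt j\,e^j$. Both claims now follow from Markov's inequality and the Borel–Cantelli lemma. ∎

**Lemma 2.4.** *For distinct $t_1,\dots,t_k\in[-T,T]$ and integers $0\le a_i\le b$,*
$$\mathbb E\prod_{i\le k}\frac{M_b(t_i)}{M_{a_i}(t_i)}\ll_{k,T}\prod_{i<l}\Big(1+\frac{e^{-\max(a_i,a_l)}}{|t_i-t_l|}\Big)^2 .$$

*Proof.* Expand the Poisson kernels. A prime $p\le P_b$ contributes the factor
$$1+\frac2p\sum\cos((t_i-t_l)\log p)+O_k(p^{-2}),$$
where the sum is over $i<l$ with $p>P_{\max(a_i,a_l)}$. For $0<|s|\le2T$, the prime number theorem gives
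$$\sum_{P_a<p\le P_b}\frac{\cos(s\log p)}p=\int_{e^a}^{e^b}\frac{\cos sv}v\,dv+O_T(1)\le\log\Big(1+\frac{e^{-a}}{|s|}\Big)+O_T(1).$$
Multiplying over $p$ proves the lemma. ∎

## 3. Conditional moments under partial orthogonality

**Proposition 3.1.** *Fix an integer $k\ge1$, $\delta>0$ and $w\in\mathcal W$. Consider a sequence of $R$-orthogonal laws with $x\to\infty$ and $R\ge x^{k+\delta}$. Then $X(x;w)$ is tight. If $(f,X)$ is any subsequential limit in law of $(f,X(x;w))$, then $f$ has law $\mathbb P$, and almost surely*
$$\mathbb E[X^i\overline X^j\mid f]=1_{i=j}\,i!\,V_w^i\quad(0\le i,j\le k,\ i+j<2k),\qquad\mathbb E[|X|^{2k}\mid f]\le k!\,V_w^k .$$

The proof takes up this section. Expectations and norms of random variables refer to $\mathbb P$ unless they are starred.

### Step 1. Separating the small primes

Put
$$n=\lfloor\log\log x-(\log\log x)^{1/4}\rfloor,\quad P=P_n,\quad\Delta=\Delta_n,\quad U=\frac{\log x}{\log P}\asymp e^{n^{1/4}},\quad\Lambda=\frac{\log x}{\sqrt U}.$$
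Call an integer *smooth* if all its prime factors are at most $P$, and *rough* if they all exceed $P$. By standard sieve estimates [T, III.5–6], the number of rough integers up to $y$ is
$$O(\Delta y)\quad(y\ge P),\qquad\Delta y+O(ye^{-U/4})\quad(y\ge\sqrt x). \tag{3.1}$$

Let $w_n$ be the convolution of $w1_{[-\log n,\log n]}$ with a standard mollifier of width $n^{-3}$. Then $w-w_n\ll e^{-|v|/2}$ everywhere. On $[-\log n,\log n]$ we have $w-w_n\ll n^{-2}$ outside $O(1)$ intervals of length $O(n^{-3})$. Hence
$$\|w-w_n\|_2^2+\sum_a\frac{|(w-w_n)(\log(x/a))|^2}a\ll\frac1n. \tag{3.2}$$
Also $\|w_n\|_1\ll1$ and $\|w_n\|_{H^1}\ll n^{O(1)}$, where $\|B\|_{H^1}^2=\|B\|_2^2+\|B'\|_2^2$.

Let $\eta(v)=\eta_0(v/\Lambda)$, where $\eta_0$ is a fixed smooth function with $1_{[-1/2,1/2]}\le\eta_0\le1_{[-1,1]}$. Define
$$
\mathcal L(B)=\sum_{d\text{ rough}}\frac{f(d)}{\sqrt d}(\eta B)\Big(\log\frac xd\Big),\qquad A(v)=n^{1/4}\sum_{a\text{ smooth}}\frac{f(a)}{\sqrt a}w_n(v-\log a).
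$$
Then $\hat A=n^{1/4}F_n\hat w_n$. Put $X'=\mathcal L(A)$, which is a linear combination of the $f(b)$ with $b\le2nx$.

The sum $X'$ differs from $n^{1/4}\sum_bf(b)b^{-1/2}w_n(\log(x/b))$ only in terms where the smooth part of $b$ exceeds $e^{\Lambda/3}$. By Rankin's trick, the sum of $1/a$ over smooth $a>e^{\Lambda/3}$ is $O(e^{-\sqrt U/3}\log P)$. This is smaller than any fixed negative power of $\log x$. So orthogonality and (3.2) give
$$
\mathbb E^*\Big|\Big(\frac n{\log\log x}\Big)^{1/4}X(x;w)-X'\Big|^2\to0,\qquad\mathbb E\,\Delta\|(1-\eta)A\|_2^2\to0. \tag{3.3}
$$
If $B$ is $\mathcal F_n$-measurable, then (3.1) and partial summation give
$$\mathbb E[|\mathcal L(B)|^2\mid\mathcal F_n]=\Delta\|\eta B\|_2^2+O(e^{-U/4}\|B\|_{H^1}^2). \tag{3.4}$$
If $\hat B$ is supported in $[-n,n]$, the error is $o(\Delta\|B\|_2^2)$.

Now define
$$\hat A_0=\hat A\,1_{[-n,n]},\qquad\hat A_1=\hat A_0\,1_{\{G_n\le-n^{1/3}\}},\qquad W=\Delta\|A_0\|_2^2,$$
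$$\phi=\frac1{1+W},\qquad\phi_\infty=\frac1{1+V_w},\qquad Y_0=\phi\mathcal L(A_0),\qquad Y_1=\phi\mathcal L(A_1).$$
Note that $\phi^2W\le1$.

We have $\mathbb EM_n(t)=1$ and $\|\hat w_n1_{[-n,n]}-\hat w\|_2^2\ll1/n$. So Plancherel's theorem and Theorem GW give $W\to V_w$ in probability. Similarly $\mathbb E\Delta\|A-A_0\|_2^2\ll n^{-1/2}$.

We claim that $\Delta\|A_0-A_1\|_2^2\to0$ in probability. As above we may replace $\hat w_n$ by $\hat w$. By Theorem GW, the contribution of $|t|>T$ is small in probability when $T$ is large. By Lemma 2.3, it then suffices to show, for fixed $T$, that
$$\sqrt n\int_{-T}^TM_n(t)1_{|G_n(t)|\le n^{1/3}}\,dt\to0\quad\text{in probability}.$$
Put $n'=\lfloor n/2\rfloor$. The conditional expectation of this quantity given $\mathcal F_{n'}$ is at most
$$\sqrt n\int_{-T}^TM_{n'}(t)\,dt\ \cdot\ \sup_y\mathbb Q_0\big(|G_n(0)-G_{n'}(0)-y|\le n^{1/3}\big).$$
The first factor is tight, and the second is $o(1)$ by the central limit theorem. This proves the claim.

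Using (3.3), (3.4), the bound $\mathbb E\|A\|_{H^1}^2\ll e^nn^{O(1)}$ and bounded convergence, we obtain
$$\|X'-\mathcal L(A_0)\|_2\to0,\qquad\|Y_0-Y_1\|_2\to0, \tag{3.5}$$
$$\sigma^2:=\mathbb E[|Y_1|^2\mid\mathcal F_n]\to\phi_\infty^2V_w\ \text{ in probability},\qquad\sigma^2\le2. \tag{3.6}$$

### Step 2. Gaussian moments

We show that, for fixed $i,j\ge0$ and uniformly in the values at the small primes,
$$\mathbb E[Y_1^i\overline{Y_1}^j\mid\mathcal F_n]=1_{i=j}\,i!\,\sigma^{2i}+o(1). \tag{3.7}$$
The argument is a contraction estimate of the kind used in the fourth moment theorem [NP].

Put $B=\phi\eta A_1$ and $\beta(d)=d^{-1/2}B(\log(x/d))$. Then $\beta$ is supported in $[\sqrt x,x^2]$, so (3.7) is clear if $ij=0$. Since $\phi^2W\le1$, $|F_n|=\Delta^{-1}e^{G_n/2}$ and $\|\hat\eta\|_1\ll1$, we have
$$
\sum_{l\in\mathbb Z}\sup_{[l,l+1]}|B|^2\ll\|B\|_{H^1}^2\ll\frac{n^2}\Delta,\qquad\sum_{l\in\mathbb Z}\sup_{[l,l+1]}|\hat B|\ll\frac{n^2e^{-n^{1/3}/2}}\Delta. \tag{3.8}
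$$

The left side of (3.7) is the sum of $\prod\beta(d_a)\prod\overline{\beta(e_b)}$ over the rough solutions of $d_1\cdots d_i=e_1\cdots e_j$. If the common product is squarefree, there is a unique matrix $(g_{ab})$ of rough integers with $d_a=\prod_bg_{ab}$ and $e_b=\prod_ag_{ab}$.

We may replace the sum over solutions by the sum over all such matrices. Indeed, a non-squarefree product is divisible by $p^2$ for some $p>P$. By standard bounds for divisor sums, such products contribute $O((\log x)^{O(1)}/P)=o(1)$ to either sum.

Sort the matrices by the bipartite graph whose edges are the pairs $(a,b)$ with $g_{ab}>1$. Graphs with an isolated vertex contribute zero, because $\beta(1)=0$. The perfect matchings give the main term in (3.7). It remains to show that each graph with a vertex of degree at least $2$ contributes $o(1)$.

Let $\mathcal R$ be the set of rough integers in $(1,x^2]$. For $\mathbf g\in\mathcal R^s$, write $|\mathbf g|=g_1\cdots g_s$. By (3.1), uniformly in $y>0$,
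$$\sum_{\mathbf g\in\mathcal R^s,\ y<|\mathbf g|\le ey}\frac1{|\mathbf g|}\ll\Delta U^{s-1}. \tag{3.9}$$
A vertex of degree $s$ carries the array $(\beta(|\mathbf g|))_{\mathbf g\in\mathcal R^s}$. By (3.8) and (3.9), its $\ell^2$ norm is $O(nU^s)$.

Next, for any coefficients $\alpha_{\mathbf g}$ and any $l$,
$$\int_l^{l+1}\Big|\sum_{\mathbf g\in\mathcal R^s}\frac{\alpha_{\mathbf g}}{|\mathbf g|^{1/2+it}}\Big|^2dt\ll\Delta U^{s-1}\sum|\alpha_{\mathbf g}|^2 .$$
To see this, majorise $1_{[l,l+1]}$ by a function with Fourier transform supported in $[-1,1]$, and expand the square. Then use (3.9) and
$$\frac{2|\alpha_{\mathbf g}\alpha_{\mathbf g'}|}{\sqrt{|\mathbf g||\mathbf g'|}}\le\frac{|\alpha_{\mathbf g}|^2}{|\mathbf g'|}+\frac{|\alpha_{\mathbf g'}|^2}{|\mathbf g|}.$$

We have $\beta(d)=\frac1{2\pi}\int\hat B(t)x^{it}d^{-1/2-it}dt$. Apply Cauchy–Schwarz on each unit interval and use (3.8). It follows that, for $s\ge2$, the matrix $(\beta(g|\mathbf g|))_{g\in\mathcal R,\,\mathbf g\in\mathcal R^{s-1}}$ has operator norm
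$$O(n^2U^se^{-n^{1/3}/2}). \tag{3.10}$$

Choose a vertex $v$ of degree at least $2$ and a neighbour $v'$. Multiply the arrays of all the other vertices, and sum over the edges meeting neither $v$ nor $v'$. By repeated use of Cauchy–Schwarz, the resulting array $C$ has $\ell^2$ norm at most the product of their $\ell^2$ norms. Up to conjugation, the contribution of the graph is
$$\sum_{\mathbf g'}\sum_{g,\mathbf g}\overline{\beta(g|\mathbf g'|)}\,\beta(g|\mathbf g|)\,C(\mathbf g,\mathbf g').$$
Here $g$ labels the edge $vv'$, while $\mathbf g$ and $\mathbf g'$ label the other edges at $v$ and $v'$. Apply (3.10) to the inner sum and Cauchy–Schwarz to the outer sum. The result is $(nU)^{O(1)}e^{-n^{1/3}/2}=o(1)$. This proves (3.7).

### Step 3. Approximation by short polynomials

Let $\tau=n^{-3}$. Define $f^\sharp(p)=f(p)e^{i\sqrt{2\tau}\gamma_p}$ for $p\le P$, where the $\gamma_p$ are independent standard real Gaussians. For $p>P$ put $f^\sharp(p)=f(p)$. For a function $Y$ of $f$, write $Y^\sharp=Y(f^\sharp)$ and $\mathcal TY=\mathbb E[Y^\sharp\mid f]$.

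Let $\Xi=\sup_{|t|\le n}|\log F_n^\sharp(t)-\log F_n(t)|$. The difference of logarithms is a sum of independent centred terms of size $O(\sqrt{\tau/p}\,|\gamma_p|)$. Their derivatives satisfy the same bound with an extra factor $\log p$. Lemma 2.2, with $\sigma\asymp1/n$ and $j=n$, gives $\|\Xi\|_s\ll\sqrt{s/n}$ for all $s\ge2$. Hence $\mathbb E(e^{3\Xi}-1)^2\to0$.

We have $e^{-2\Xi}\le\phi^\sharp/\phi\le e^{2\Xi}$, and therefore
$$|\phi^\sharp\hat A_0^\sharp-\phi\hat A_0|\le(e^{3\Xi}-1)\phi|\hat A_0|.$$
Apply (3.4), conditioning also on the $\gamma_p$, and use $\phi^2W\le1$ and Jensen's inequality. This gives
$$\|\mathcal TY_0-Y_0\|_2+\|(\mathcal T\phi-\phi)\mathcal L(A_0)\|_2+\|\mathcal T\phi-\phi\|_2\to0. \tag{3.11}$$

**Lemma 3.2.** *Fix $s>2$. There are $D=n^{O_s(1)}$ and a linear operator $\Pi$, acting only on the variables $(f(p))_{p\le P}$, such that $\|\Pi-\mathcal T\|_{L^s\to L^s}\le e^{-n^2}$. Every $\Pi Y$ is a polynomial of degree at most $D$ in these variables and their conjugates.*

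*Proof.* For $|\omega|<1$, let $\mathcal T_\omega$ multiply $\prod_{p\le P}f(p)^{k_p}$ by $\omega^{\sum k_p^2}$. This operator is analytic in $\omega$, and $\mathcal T=\mathcal T_{e^{-\tau}}$.

The family $\mathcal T_{e^{-z}}$, $z>0$, is a symmetric Markov semigroup. By Stein's theorem [S, Ch. III, §2], such a semigroup is contractive on $L^s$ throughout the sector $|\arg z|<\pi/s$. The corresponding set of $\omega$, with $0$ added, contains a neighbourhood of $[0,1)$ and a truncated sector about this segment with vertex $1$. So if $\alpha=\alpha(s)>0$ is small, then $\psi(\zeta)=1-(1-\zeta)^\alpha$ maps the unit disc into this set.

Write $\mathcal T_{\psi(\zeta)}=\sum_lC_l\zeta^l$. Cauchy's estimate gives $\|C_l\|_{L^s\to L^s}\le1$. Since $\psi(0)=0$, the operator $C_l$ kills all monomials with $\sum k_p^2>l$.

We have $\psi(\zeta_0)=e^{-\tau}$ for $\zeta_0=1-(1-e^{-\tau})^{1/\alpha}$, and $1-\zeta_0\asymp n^{-3/\alpha}$. Take $\Pi=\sum_{l\le D}C_l\zeta_0^l$ with $D=\lceil n^{3+3/\alpha}\rceil$. The error is at most $\zeta_0^D/(1-\zeta_0)\le e^{-n^2}$ for large $n$. ∎

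Take $s=4k$, and set $\tilde Y=\Pi Y_1$ and $Q=\Pi\phi$. By (3.7), $Y_1$ and $\tilde Y$ are bounded in $L^{4k}$. By (3.5) and (3.11), $\|\tilde Y-Y_1\|_2\to0$. Hence $\|\tilde Y-Y_1\|_{2k}\to0$ by interpolation.

The usual divisor sum bound gives $\|X'\|_4\ll(\log x)^{O(1)}=e^{O(n)}$. Moreover,
$$QX'-Y_0=(Q-\mathcal T\phi)X'+(\mathcal T\phi)(X'-\mathcal L(A_0))+(\mathcal T\phi-\phi)\mathcal L(A_0),$$
and each term on the right tends to zero in $L^2$.

Let $\Theta$ be any fixed trigonometric polynomial on $\Omega$, and let $0\le i,j\le k$. Together with (3.6) and (3.7), the above gives
$$\mathbb E|QX'-\tilde Y|^2\to0,\qquad\mathbb E|Q-\Theta|^2\to\mathbb E|\phi_\infty-\Theta|^2, \tag{3.12}$$
$$\mathbb E\,\Theta\tilde Y^i\overline{\tilde Y}^j\to1_{i=j}\,i!\,\mathbb E\,\Theta(\phi_\infty^2V_w)^i. \tag{3.13}$$

### Step 4. Transfer

We have $P^De^\Lambda=x^{o(1)}$. So $Q$, $QX'$ and $\tilde Y$ are linear combinations of terms $f(a)\overline{f(b)}$ with $a\le x^{1+o(1)}$ and $b\le x^{o(1)}$. The left sides in (3.12) and (3.13) therefore involve only terms with $a,b\le x^{k+o(1)}\le R$. They are thus unchanged when $\mathbb E$ is replaced by $\mathbb E^*$.

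Since $R\to\infty$, the laws $\mathbb P^*$ converge weakly to $\mathbb P$. Let $(f,Q_\infty)$ be a subsequential limit of $(f,Q)$ under $\mathbb P^*$. By (3.12) and Fatou's lemma, $\|Q_\infty-\Theta\|_2\le\|\phi_\infty-\Theta\|_2$ for every $\Theta$. Letting $\Theta\to\phi_\infty$ in $L^2$ shows that $Q_\infty=\phi_\infty(f)>0$.

Since $QX'$ is bounded in $L^2(\mathbb P^*)$, it follows that $X'$ is tight. By (3.3), so is $X(x;w)$. Along a subsequence on which $(f,X(x;w))\to(f,X)$, we have $(f,\tilde Y)\to(f,\phi_\infty X)$ in law.

Now pass to the limit in (3.13). For $i+j<2k$ we have uniform integrability. For $i=j=k$ we use Fatou's lemma with $\Theta\ge0$. As $\Theta$ is arbitrary, and $\phi_\infty$ is a positive function of $f$, Proposition 3.1 follows. ∎

## 4. The critical chaos is additively sparse

Write $\|\theta\|$ for the distance from $\theta$ to $\mathbb Z$, and put $e(\theta)=e^{2\pi i\theta}$.

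**Definition.** A finite non-atomic measure $\nu$ on $\mathbb R/\mathbb Z$ is *sparse* if, for every integer $k\ge3$, there are an integer $H\ge k$ and points $\theta_1,\dots,\theta_J$ such that:

* **(S1)** the arcs $I_j=\{\theta:\|\theta-\theta_j\|\le1/(kH)\}$ cover everything except a set of $\nu$-measure at most $1/k$;
* **(S2)** $\|\sum c_j\theta_j\|\ge1/H$ for all integers $c_j$ with $0<\sum|c_j|\le k$.

**Proposition 4.1.** *Let $w\in\mathcal W$. Let $\nu_f$ be the image of $\frac1{2\pi}|\hat w|^2m_f$ under the map $t\mapsto\frac{t\log2}{2\pi}\bmod1$. Then $\nu_f$ is almost surely sparse.*

Fix $T,K\ge1$. Implied constants in this section may depend on them. Let $\mathcal B_n$ be the event that (2.1) holds for all $1\le j\le n$ and $|t|\le T$, and let $\mathcal B=\bigcap_n\mathcal B_n$. By Lemma 2.3, $\mathbb P(\mathcal B)\to1$ as $K\to\infty$. So in the next two lemmas it suffices to work on $\mathcal B$.

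Let $h$ be a large integer, and put
$$\ell=\lfloor h^{0.6}\rfloor,\qquad G^*(t)=\max_{h\le j\le2h}G_j(t).$$
Call $t\in[-T,T]$ *good* if

1. $|G_j(t)|\le h^{0.51}$ for all $j\le2h$, and
2. $G^*(t)\ge G^*(s)+1$ for all $s\in[-T,T]$ with $e^{-h}<|s-t|<e^{-h+\ell}$.

The remaining points are *bad*, and they form a relatively open set. By condition 2, no two good points are at a distance in $(e^{-h},e^{-h+\ell})$.

**Lemma 4.2.** *The $m$-measure of the set of bad points tends to $0$ in probability as $h\to\infty$.*

*Proof.* Along a subsequence, $\sqrt nM_n\,dt\to m$ vaguely almost surely. The portmanteau theorem and Fatou's lemma give
$$\mathbb E[1_{\mathcal B}\,m(\text{bad points})]\le\limsup_{n\to\infty}\sqrt n\int_{-T}^T\mathbb Q_t(\mathcal B_n,\ t\text{ bad})\,dt.$$
Condition on $\mathcal F_{2h}$, and apply Lemma 2.1 to the walk after time $2h$. The right side is then
$$\ll\sup_{|t|\le T}\mathbb E_{\mathbb Q_t}\big[h^{1/4}+|G_{2h}(t)|\,;\ \mathcal B_{2h},\ t\text{ bad}\big].$$
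Condition 1 fails with $\mathbb Q_t$-probability $O(h\exp(-ch^{0.02}))$, and this contributes $o(1)$ by Cauchy–Schwarz. When condition 1 holds, the integrand is at most $2h^{0.51}$. So it suffices to prove
$$\mathbb Q_t(\mathcal B_{2h},\ \text{condition 2 fails at }t)\ll h^{-0.6}. \tag{4.1}$$

Put $y=h^{0.4}$. Applying Lemma 2.1 on $[0,h]$ and again on $[h,2h]$ gives
$$\mathbb Q_t\big(\mathcal B_{2h},\ G^*(t)\le G_h(t)+3y\big)\ll\frac1{\sqrt h}\cdot\frac y{\sqrt h}=h^{-0.6}.$$
The subgaussian tail bound gives
$$\mathbb Q_t\Big(\max_{h-2\ell\le i\le h}G_i(t)>G_h(t)+y\Big)\ll\ell\exp(-ch^{0.2}).$$

Suppose that neither event occurs, that $\mathcal B_{2h}$ holds, and that condition 2 fails. Then $G_j(s)>G_h(t)+3y-1$ for some $j\in[h,2h]$ and some $s$ as in condition 2.

Move $s$ towards $t$ until $s=t+le^{-j}h^{-2}$ with $l\in\mathbb Z$. By (2.1), this changes $G_j(s)$ by at most $1$. We now have $\frac12e^{-h}\le|s-t|<e^{-h+\ell}$.

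Put $i=\lfloor-\log(h^2|s-t|)\rfloor$, which lies in $[h-2\ell,h]$. By (2.1) again,
$$G_i(s)\le G_i(t)+1\le G_h(t)+y+1.$$
Hence $G_j(s)-G_i(s)\ge y$. For given $j$ and $l$, Markov's inequality and Lemma 2.4 bound the $\mathbb Q_t$-probability of this last event by
$$\ll e^{-y+i-j}\,\mathbb E\frac{M_j(t)M_j(s)}{M_i(t)M_i(s)}\ll e^{-y+i-j}h^4\ll\frac{e^{-y}h^4}{|l|}.$$
Summing over $j\in[h,2h]$ and $0<|l|\le e^{2h}$ gives $O(h^6e^{-y})$. This proves (4.1). ∎

**Lemma 4.3.** *Fix nonzero integers $c_1,\dots,c_k$. With probability $1-o(1)$ as $h\to\infty$, there are no good points $t_1,\dots,t_k$ at mutual distances at least $e^{-h+\ell}$ such that*
$$\Big\|\frac{\log2}{2\pi}\sum c_it_i\Big\|\le e^{-h+\ell/2}.$$

*Proof.* Let $\mathcal D\subset[-T,T]^k$ be the deterministic set of tuples with mutual distances at least $\frac12e^{-h+\ell}$ and with $\|\frac{\log2}{2\pi}\sum c_it_i\|\le2e^{-h+\ell/2}$. Let $\mathcal D'$ be the random subset on which $|G_j(t_i)|\le2h^{0.51}$ for all $i$ and all $j\le h$.

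Suppose $\mathcal B$ holds and a tuple as in the lemma exists. By (2.1), we may move each coordinate by up to $e^{-h}h^{-2}$ within $[-T,T]$ and stay in $\mathcal D'$. So $\operatorname{vol}\mathcal D'\ge(e^{-h}h^{-2})^k$.

For a tuple in $\mathcal D$, put
$$d_i=\min\big(1,\min_{l<i}|t_i-t_l|\big),\qquad a_i=\lfloor\log(1/d_i)\rfloor\le h,$$
with $d_1=1$. By Lemma 2.4, the product $\prod_iM_h(t_i)/M_{a_i}(t_i)$ has expectation $O(1)$. If the tuple lies in $\mathcal D'$, this product is $\gg\prod_ie^{h-a_i-4h^{0.51}}$. Markov's inequality therefore gives
$$\mathbb E\operatorname{vol}\mathcal D'\ll e^{-kh+4kh^{0.51}}\int_{\mathcal D}\prod_i\frac{dt_i}{d_i}.$$

Given the other variables, $t_k$ lies in a set of measure $O(e^{-h+\ell/2})$, and $1/d_k\ll e^{h-\ell}$. So the integral over $t_k$ is $O(e^{-\ell/2})$. The integrals over $t_{k-1},\dots,t_1$, taken in that order, are each $O(h)$. Thus
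$$\mathbb E\operatorname{vol}\mathcal D'\ll h^ke^{-kh+4kh^{0.51}-\ell/2}=o\big((e^{-h}h^{-2})^k\big).$$
Markov's inequality completes the proof. ∎

*Proof of Proposition 4.1.* The measure $\nu_f$ is finite and non-atomic by Theorem GW. Fix $k\ge3$ and $\varepsilon>0$. Choose $T$ so that, with probability at least $1-\varepsilon$, the range $|t|>T$ contributes mass at most $1/(2k)$ to $\nu_f$.

Take a maximal set of good points $t_j$ with mutual distances at least $e^{-h+\ell}$. Every good point is at distance less than $e^{-h+\ell}$ from some $t_j$, and hence at distance at most $e^{-h}$ from it.

Put $\theta_j=t_j\log2/(2\pi)$ and $H=\lceil e^{h-\ell/2}\rceil$. By Lemmas 4.2 and 4.3, (S1) and (S2) hold with probability at least $1-\varepsilon-o(1)$. Letting $h\to\infty$ and then $\varepsilon\to0$ shows that, for each $k$, suitable $H$ and $\theta_j$ exist almost surely. ∎

## 5. A sparse spectrum forces Gaussian behaviour

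Let $\nu$ be a finite measure on $\mathbb R/\mathbb Z$. Call a sequence $(X_u)_{u\in\mathbb Z}$ of complex random variables a *$\nu$-process* if, for every finitely supported $(c_u)$,
$$\mathbb E\Big|\sum c_uX_u\Big|^2=\int\Big|\sum c_ue(u\theta)\Big|^2d\nu,\qquad\mathbb E\Big|\sum c_uX_u\Big|^4\le2\Big(\mathbb E\Big|\sum c_uX_u\Big|^2\Big)^2 .$$
We do not assume that the process is strictly stationary.

**Proposition 5.1.** *Let $\nu$ be sparse, with total mass $v$. Let $\Phi:\mathbb C\to\mathbb R$ be bounded and Lipschitz. Then, uniformly over all $\nu$-processes,*
$$\frac1H\sum_{u=1}^H\big|\mathbb E\Phi(X_u)-\mathbb E\Phi(\sqrt vZ)\big|\to0\qquad(H\to\infty).$$

*Proof.* We may assume $\mathbb E\Phi(\sqrt vZ)=0$. A shift of a $\nu$-process is again a $\nu$-process. So, by splitting long intervals into blocks, it suffices to prove the uniform statement along one sequence of $H$. We take $H=H_k$, $\theta_j$ and $I_j$ from the definition of sparseness, and let $k\to\infty$. The process may depend on $k$.

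By (S2), the arcs $I_j$ are disjoint. Since $\nu$ is non-atomic, $\rho:=\sum\nu(I_j)^2\to0$.

The map $e(u\,\cdot)\mapsto X_u$ extends to a linear isometry $\mathcal I$ from $L^2(\nu)$ to the square integrable random variables. It satisfies $\mathbb E|\mathcal Ig|^4\le2\|g\|_{L^2(\nu)}^4$. Put $a_j=\mathcal I1_{I_j}$ and $X_u^\circ=\sum_ja_je(u\theta_j)$. By (S1),
$$\mathbb E|X_u-X_u^\circ|^2\ll\frac1k+v\Big(\frac u{kH}\Big)^2. \tag{5.1}$$

We have $\mathbb E\sum|a_j|^4\le2\rho$. Next apply the fourth moment bound to $g=\sum\zeta_j1_{I_j}$, and average over independent $\zeta_j$ that are uniform on the unit circle. This gives
$$\mathbb E\Big[2\Big(\sum|a_j|^2\Big)^2-\sum|a_j|^4\Big]\le2\Big(\sum\nu(I_j)\Big)^2 .$$
So $\sum|a_j|^2$ has variance at most $\rho$, and its mean $\sum\nu(I_j)$ tends to $v$.

Let $(a_j')$ be an independent copy of $(a_j)$. The $a_j$ are orthogonal, so $\mathbb E|\sum a_j\overline{a_j'}|^2=\rho$. Thus, in probability,
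$$\sum|a_j|^2\to v,\qquad\sum|a_j'|^2\to v,\qquad\sum a_j\overline{a_j'}\to0,\qquad\max_j(|a_j|+|a_j'|)\to0. \tag{5.2}$$

Fix a Schwartz function $\kappa\ge0$ that is positive on $[0,1]$, has integral $1$, and satisfies $\int\kappa(y)e(y\xi)\,dy=0$ for $|\xi|\ge1$. By Poisson summation, $\kappa_H(u)=H^{-1}\kappa(u/H)$ is a probability distribution on $\mathbb Z$, and
$$\sum_u\kappa_H(u)e(u\theta)=0\qquad\text{whenever }\|\theta\|\ge1/H.$$
So by (S2), if $u$ has law $\kappa_H$, the variables $e(u\theta_j)$ have the same mixed moments of order at most $k$ as the independent variables $\zeta_j$.

Consider deterministic coefficients satisfying (5.2). By Lindeberg's theorem, $(\sum a_j\zeta_j,\sum a_j'\zeta_j)$ converges in law to a pair of independent copies of $\sqrt vZ$. By Khintchine's inequality, all moments converge too. By the method of moments, the same limit law holds with $e(u\theta_j)$ in place of $\zeta_j$.

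For our random coefficients, it follows that
$$\sum_u\kappa_H(u)\,\Phi\Big(\sum_ja_je(u\theta_j)\Big)\Phi\Big(\sum_ja_j'e(u\theta_j)\Big)\to0$$
in probability. Taking expectations gives $\sum_u\kappa_H(u)(\mathbb E\Phi(X_u^\circ))^2\to0$. The proposition now follows from Cauchy–Schwarz and (5.1), since $\kappa_H(u)\gg1/H$ for $1\le u\le H$. ∎

## 6. Proofs of the theorems

### Proof of Theorem 3

(a) Proposition 3.1 applies for every $k$. So, conditionally on $f$, any subsequential limit has all the moments of $\sqrt{V_w}Z$. A Gaussian law is determined by its moments.

(c) Tightness and the upper bound follow from Proposition 3.1 with $k=1$, together with Jensen's inequality. With $k=2$, Hölder's inequality gives
$$V_w^{2-q}=\mathbb E[|X|^2\mid f]^{2-q}\le\mathbb E[|X|^{2q}\mid f]\,(2V_w^2)^{1-q}.$$
This gives the lower bound.

(b) It suffices to find one $H$ and one $x_0$ for which the inequality holds with $\varepsilon/2$. All sufficiently large $H$ are then handled by splitting into blocks.

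Suppose there is no such pair. Then for each $H$ there is a sequence $(x,R,\mathbb P^*)$, with $x\to\infty$ and $R\ge x^{2+\delta}$, along which the average exceeds $\varepsilon/2$.

Put $w_u=w(\cdot+u\log2)$. Then $\hat w_u(t)=2^{itu}\hat w(t)$, and $X(2^ux;w)=(1+o(1))X(x;w_u)$ for fixed $u$. By tightness, we may pass to a subsequence along which $(f,(X(x;w_u))_{u\in\mathbb Z})$ converges in law, say to $(f,(X_u^{(H)})_u)$.

Apply Proposition 3.1 with $k=2$ to all finite sums $\sum c_uw_u$ with $c_u\in\mathbb Q(i)$. It shows that, for almost every $f$, the conditional law of $(X_u^{(H)})_u$ is that of a $\nu_f$-process. By Propositions 4.1 and 5.1, the uniformly bounded functions
$$b_H(f)=\frac1H\sum_{u=1}^H\Big|\mathbb E[\Phi(X_u^{(H)})\mid f]-\mathbb E[\Phi(\sqrt{V_w}Z)\mid f]\Big|$$
tend to zero $\mathbb P$-almost surely as $H\to\infty$. But $\mathbb Eb_H\ge\varepsilon/2$ for every $H$, which is a contradiction. ∎

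### Proof of Theorem 1

Take $R=r/3$. Regard each character as an element of $\Omega$ by changing its value at the prime $r$ to $1$. The uniform measures on all characters, on the even characters and on the odd characters are each $R$-orthogonal.

If $x\le\sqrt r$, then $N(x,\chi)=|X(x;w_0)|$ with $w_0(v)=e^{-v/2}1_{v\ge0}$. Here $\hat w_0(t)=1/(\frac12+it)$, so $V_{w_0}=V$.

If $x>\sqrt r$, we use Pólya's expansion [MV, §9.4]. For non-principal $\chi$,
$$S(x,\chi)=\frac{\tau(\chi)}{2\pi i}\sum_{0<|a|\le R}\frac{\overline\chi(a)}a\big(1-e(-a/L)\big)+O(\log r),\qquad|\tau(\chi)|=\sqrt r.$$
Combining the terms $a$ and $-a$ gives $N(x,\chi)=|X(L;w_\pm)|+o(1)$ with $f=\overline\chi$. The sign is that of $\chi(-1)$, and
$$w_+(v)=\frac{e^{v/2}}\pi\sin(2\pi e^{-v}),\qquad w_-(v)=\frac{e^{v/2}}\pi\big(1-\cos(2\pi e^{-v})\big).$$
With $s=-\frac12+it$, the classical Mellin transforms give
$$\hat w_+(t)=\frac{\Gamma(s)\sin(\pi s/2)}{\pi(2\pi)^s},\qquad\hat w_-(t)=-\frac{\Gamma(s)\cos(\pi s/2)}{\pi(2\pi)^s}.$$
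We have
$$|\Gamma(s)|^2=\frac\pi{(\frac14+t^2)\cosh\pi t},\qquad|\sin(\pi s/2)|^2=|\cos(\pi s/2)|^2=\tfrac12\cosh\pi t.$$
So $|\hat w_\pm(t)|^2=1/(\frac14+t^2)$. Hence $w_\pm\in\mathcal W$ and $V_{w_\pm}=V$. The principal character has weight $1/(r-1)$, so it does not affect limit laws.

By (1.1) with an exponent $q'\in(q,1)$, the variables $N(x,\chi)^{2q}$ are uniformly integrable. The law of $\sqrt V|Z|$ is continuous, with tail $\mathbb Ee^{-\lambda^2/V}$ and $2q$-th moment $\Gamma(1+q)\mathbb EV^q$. So, for given $\varepsilon$, we have $\mathcal E(r,x)\le\varepsilon$ as soon as the averages of finitely many fixed bounded Lipschitz functions of $N(x,\chi)$ are close enough to their values for $\sqrt V|Z|$.

Parts (a) and (c), and the first assertion of (b), now follow from the corresponding parts of Theorem 3. In (b), if $L_0$ is large then all the lengths lie on the same side of $\sqrt r$. So their values of $L$ also form a dyadic progression.

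Finally, apply (b) to the terms of $(2^ux_1)_u$ in each of the intervals $[r^\delta,r^{1/2-\delta}]$ and $[r^{1/2+\delta},r^{1-\delta}]$. Integrate over $x_1\in[1,2)$ against $dx_1/x_1$. For large $r$, this shows that $\mathcal E(r,x)\le\varepsilon$ outside a set of logarithmic measure at most $(4\delta+\varepsilon)\log r$. Letting $\delta,\varepsilon\to0$ slowly gives the sets $\mathcal X_r$. ∎

### Proof of Theorem 2

Multiplication by a fixed $g\in\Omega$ preserves $R$-orthogonality, so Theorem 3 applies to $g\chi$ uniformly in $g$.

For zeta sums, put $R=T/\log T$. Add to $t$ an independent variable with characteristic function $(1-R|\xi|)^+$. This changes the law of $t$ by $o(1)$ in total variation. For distinct $a,b\le R$ we have $|\log(a/b)|\ge1/R$, so the new law of $a\mapsto a^{it}$ is $R$-orthogonal.

In both cases we apply Theorem 3 with $w=w_0$ and argue as above. Uniform integrability comes from the analogues of (1.1) in [H1, Theorems 2 and 3]. ∎
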